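# On the Erdős discrepancy problem for products of shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the sums
$$\sum_{k\le n}a(d(k+h_1))\cdots a(d(k+h_\ell)),$$
where $a$ is an arbitrary sequence of signs and the shifts $h_j$ are distinct. For $\ell=1$ they are unbounded in $d$ and $n$, by Tao's solution of the Erdős discrepancy problem. We prove that they are unbounded for every odd $\ell$, and give counterexamples for every even $\ell$. They are unbounded for all $\ell$ if the two-point correlations of $a$ vanish along arithmetic progressions. In particular, every Chowla sum of the Liouville function is unbounded. We also show that exactly four completely multiplicative sign sequences $f$ have bounded sums $\sum_{k\le n}f(k)f(k+1)$.

With a weight $e^{2\pi i\alpha k^2}$, $\alpha$ irrational, we prove unboundedness for all $\ell$ and arbitrary unimodular sequences. These results settle a problem of Frantzikinakis, whose unweighted case goes back to Klurman and Teräväinen.

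## 1. Introduction

This paper extends the Erdős discrepancy theorem from single values of a sequence to products of neighbouring values. We use dilation by primes and second moments, which also appear in the work of Kanigowski, Lemańczyk, Richter and Teräväinen [KLRT] on local Fourier uniformity.

We write $\lambda$ for the Liouville function, $\mathbb S$ for the unit circle and $e(t)=e^{2\pi it}$. The symbol $\mathbb E$ denotes an average over a finite set, and $\mathbb E^{\log}_{n\le N}F(n)=\frac1{\log N}\sum_{n\le N}F(n)/n$.

### 1.1. Discrepancy of products of shifts

Tao [Ta1] proved that $\sup_{d,n}|\sum_{k\le n}a(dk)|=\infty$ for every $a\colon\mathbb N\to\mathbb S$. Frantzikinakis proposed the following extension. Its case $w=1$, $a=b$ had been raised by Klurman and Teräväinen at the 2018 AIM workshop on Sarnak's conjecture.

**Problem 1** ([Fr, Problem 1]). Let $w(k)=1$, or $w(k)=e(\alpha k^2)$ with $\alpha$ irrational. Do all $a,b\colon\mathbb N\to\mathbb S$ satisfy
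$$\sup_{d,n}\Big|\sum_{k\le n}a(dk)\,b(d(k+1))\,w(k)\Big|=\infty\,?$$

The same question is asked in [Fr] for longer products, and the weighted case is proved there for multiplicative sequences. Tao's reduction from arbitrary sequences to multiplicative ones uses linearity in $a$, so it is not available for products.

The unweighted case was open even for $a=b=\lambda$. It is remarked in [Fr] that it was unclear how to prove $\limsup_n|\sum_{k\le n}\lambda(k)\lambda(k+1)|\ge5$. The known cases of Chowla's conjecture [Ta2, TT], including the recent two-point case with ordinary averages [OAI], bound such sums from above. A lower bound by a direct second moment computation would require four-point correlations.

### 1.2. Products of odd length

A *pattern of length* $\ell$ is a set of integers $\mathbf h=\{0=h_1<\dots<h_\ell\}$. For $a\colon\mathbb N\to\{-1,1\}$, put
$$\operatorname{disc}_{\mathbf h}(a)=\sup_{d,n\in\mathbb N}\Big|\sum_{k\le n}\prod_{j=1}^{\ell}a(d(k+h_j))\Big|.$$
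The normalisation $h_1=0$ does not affect finiteness. Our main theorem contains the Erdős discrepancy theorem as the case $\ell=1$.

**Theorem 1.1.** *If $\mathbf h$ has odd length, then $\operatorname{disc}_{\mathbf h}(a)=\infty$ for every $a\colon\mathbb N\to\{-1,1\}$.*

The parity assumption is necessary, for an elementary reason.

**Proposition 1.2.** *For every even $\ell$ there are a pattern $\mathbf h$ of length $\ell$ and a completely multiplicative $f\colon\mathbb N\to\{-1,1\}$ with $\operatorname{disc}_{\mathbf h}(f)=1$. For $\ell=2$ one can take $\mathbf h=\{0,1\}$.*

Hence the unweighted case of Problem 1 has a negative answer. The simplest counterexample is the regular paperfolding sequence.

### 1.3. Products of even length

Every counterexample must have nontrivial two-point correlations.

**Theorem 1.3.** *Suppose that $a\colon\mathbb N\to\{-1,1\}$ satisfies*
$$\lim_{N\to\infty}\mathbb E^{\log}_{n\le N}\,a(Qn+i)\,a(Qn+j)=0\qquad(Q\ge1,\ 0\le i<j).\tag{1.1}$$
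*Then $\operatorname{disc}_{\mathbf h}(a)=\infty$ for every pattern $\mathbf h$.*

Call a completely multiplicative $f\colon\mathbb N\to\{-1,1\}$ *non-pretentious* if $\sum_{f(p)\ne\chi(p)}1/p=\infty$ for every real Dirichlet character $\chi$. Every such $f$ satisfies (1.1), by [Ta2, Corollary 1.5] and [MRT, Lemma C.1]. Since dilating $f$ only multiplies it by a sign, we obtain the following.

**Corollary 1.4.** *If $f$ is non-pretentious, and in particular if $f=\lambda$, then for every pattern*
$$\sup_n\Big|\sum_{k\le n}f(k+h_1)\cdots f(k+h_\ell)\Big|=\infty.$$

For two consecutive values we can list all multiplicative exceptions. Let $\chi_{-4}$ and $\chi_{-8}$ be the odd real primitive characters of conductors $4$ and $8$.

**Theorem 1.5.** *Let $f\colon\mathbb N\to\{-1,1\}$ be completely multiplicative. The sums $\sum_{k\le n}f(k)f(k+1)$ are bounded if and only if $f$ agrees with $\chi_{-4}$, or with $\chi_{-8}$, on the odd integers.*

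### 1.4. Polynomial weights

The weighted case of Problem 1 has a positive answer, for products of any length.

**Theorem 1.6.** *Let $a_1,\dots,a_\ell\colon\mathbb N\to\mathbb S$ be arbitrary, and let $h_1,\dots,h_\ell\ge0$ be integers. If $P$ is a real polynomial of degree at least $2$ with irrational leading coefficient, then*
$$\sup_{d,n}\Big|\sum_{k\le n}e(P(k))\prod_{j=1}^\ell a_j(d(k+h_j))\Big|=\infty.$$

The proofs give no rate of growth. We also do not classify the non-multiplicative exceptions of even length.

### 1.5. A dynamical interpretation and covariant measures

Let $K$ be a compact metric space. On $K$-valued sequences, define the shift $(Sx)_n=x_{n+1}$ and the dilations $(D_dx)_n=x_{dn}$. Let $\widehat{\mathbb Z}$ be the ring of profinite integers, and put
$$T(x,\omega)=(Sx,\omega+1)\qquad\text{on }K^{\mathbb Z}\times\widehat{\mathbb Z}.$$
Under a $T$-invariant probability measure $\mu$, the coordinate $\omega$ is Haar distributed. We write $\mu_Q$ for $\mu$ conditioned on $Q\mid\omega$. This measure is $T^Q$-invariant.

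We call $\mu$ *covariant* if, for every $d$, the map $(x,\omega)\mapsto(D_dx,\omega/d)$ sends $\mu_d$ to $\mu$. It then sends $\mu_{dQ}$ to $\mu_Q$ for every $Q$. Closely related models for $\lambda$, based on a construction of Tao, are studied by Sawin [Sa].

Let $\nu$ be a probability measure on $K^{\mathbb N}$ that is *dilation invariant*, meaning invariant under every $D_d$. Extend sequences to $\mathbb Z$ by a constant. A *Furstenberg system* of $\nu$ is a weak limit point of
$$\mathbb E^{\log}_{n\le N}\int\delta_{(S^na,\,n)}\,d\nu(a).$$
Any such measure is covariant, because $D_dS^{dm}=S^mD_d$ and, for bounded $F$,
$$\mathbb E^{\log}_{n\le N}\,d\,1_{d\mid n}F(n)=\mathbb E^{\log}_{m\le N}F(dm)+o(1).$$

For example, the law of $a(n)=e(\beta n)$, with $\beta$ uniform on $\mathbb T$, is dilation invariant. Its Furstenberg system has the factor $(\beta,y)\mapsto(\beta,y+\beta)$. Thus local Fourier uniformity, and the analogue of Chowla's conjecture, fail in our setting.

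### 1.6. Strategy of the proofs

#### 1.6.1. Proofs of Theorems 1.1 and 1.3

In [KLRT, Section 4.2], an estimate assumed only for frequencies in an interval is extended to all frequencies by dilating logarithmic averages by primes. We use a similar dilation to pass from homogeneous progressions to arbitrary progressions with prime step. Where [KLRT] uses Elliott's inequality, we use Tao's entropy decrement argument [Ta2].

Assuming bounded discrepancy, we choose a dilation invariant measure whose partial sums have the least expected oscillation, and consider its Furstenberg system.

- If $x$ is independent of $\omega$, van der Waerden's theorem gives long constant runs, which is impossible.
- Otherwise, we show that the sign at a highly divisible integer is not determined by the signs around it. Changing this sign moves the partial sums on its right relative to those on its left. One of the two halves then has smaller expected oscillation, contradicting minimality.

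The second case is a form, for arbitrary sequences, of the mechanism behind the logarithmic growth of modified Dirichlet characters [BCC, Ta1].

For odd $\ell$, changing one sign changes an odd number of terms, so the partial sums always move. For even $\ell$ the changes may cancel. We show that frequent cancellation forces approximate periodicity, and exclude this by a second moment bound (compare [KLRT, Lemma 2.2]). The passage from a product relation to periodicity is related to the "99% Elliott" argument of Teräväinen [Te].

#### 1.6.2. Proofs of Theorems 1.5 and 1.6

Theorem 1.5 follows from Corollary 1.4 and Fourier analysis on $\widehat{\mathbb Z}$. For Theorem 1.6 we follow the second moment argument of [Fr]. Dilation by primes lets us apply a theorem of Frantzikinakis and Host [FH] without any multiplicativity.

## 2. Dilation by primes

Throughout, $W$ denotes a primorial $2\cdot3\cdots p$. A *cylinder function* is a continuous function of finitely many coordinates. When the limit exists in $L^2$, we write
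$$\mathbb E^W_tF_t=\lim_{N\to\infty}\mathbb E_{t\le N,\ (t,W)=1}F_t.$$
This average is unchanged if $t$ is translated by a multiple of $W$.

### 2.1. Results from ergodic theory

In the next two theorems, $T$ is any invertible probability preserving transformation, $I\subset\mathbb Z\setminus\{0\}$ is finite, and the functions $f_i$ are bounded.

**Theorem 2.1** (Host–Kra [HK1]; see also [Le, HK2]). *The limit $\mathbb E^W_t\prod_{i\in I}T^{it}f_i$ exists. If $T$ is ergodic, there is a factor $\mathcal Z$, depending only on the system, with the following properties.*

1. *The limit is unchanged if each $f_i$ is replaced by $\mathbb E[f_i\mid\mathcal Z]$.*
2. *For each bounded $f$ and $\varepsilon>0$, there is a factor $\mathcal Y$ with $\|\mathbb E[f\mid\mathcal Z]-\mathbb E[f\mid\mathcal Y]\|_1\le\varepsilon$, such that only finitely many eigenvalues of $\mathcal Y$ are roots of unity.*

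Here $\mathcal Z$ is the join of all Host–Kra factors, and $\mathcal Y$ is an ergodic nilsystem. The next result rests on the Gowers uniformity of the primes, due to Green, Tao and Ziegler.

**Theorem 2.2** ([FHK, Theorem 1.3 and Proposition 3.6]). *The following limits exist in $L^2$ and are equal:*
$$\lim_{N\to\infty}\mathbb E_{p\le N}\prod_{i\in I}T^{ip}f_i=\lim_{W\to\infty}\mathbb E^W_t\prod_{i\in I}T^{it}f_i.$$

For a $T$-invariant measure on $K^{\mathbb Z}\times\widehat{\mathbb Z}$ and a cylinder function $\psi$ on $K^{\mathbb Z}$, define
$$M_W\psi(x)=\mathbb E^W_t\,\psi(D_tx).$$
By Stone–Weierstrass, the two theorems show that this limit exists, and that it converges to $\lim_N\mathbb E_{p\le N}\psi\circ D_p$ as $W\to\infty$.

### 2.2. Reduction to progressions with prime step

The following is Tao's identity [Ta2] for covariant measures. We use the form of the entropy decrement argument given in [TT].

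**Proposition 2.3.** *Let $\mu$ be covariant. For every cylinder function $\psi$ and every $Q\ge1$,*
$$\int\psi\,d\mu_Q=\lim_{N\to\infty}\mathbb E_{p\le N}\int\psi\circ D_p\,d\mu_Q=\lim_{W\to\infty}\int M_W\psi\,d\mu_Q.$$

*Proof.* The two limits exist and agree by Theorem 2.2. Applying a finite partition of $K$ to each coordinate preserves covariance. By uniform approximation, we may therefore assume that $K$ is finite. We may also assume that $\psi$ takes values in $[-1,1]$ and depends only on the coordinates in $[-L,L]$.

Fix $m_0$ with $2^{m_0}>Q$. For $m\ge m_0$, let $\mathbb P_m$ be the set of primes in $(2^m,2^{m+1}]$, and define
$$U_m=(\omega\bmod p)_{p\in\mathbb P_m},\qquad V_m=(\omega\bmod Q,\,U_{m_0},\dots,U_{m-1}).$$
Let $X_m$ be the restriction of $x$ to $(-L2^{m+1},(L+1)2^{m+1}]$, an interval of length $n_m=(4L+2)2^m$. Put $I_m=\mathbf I(X_m;U_m\mid V_m)$, where $\mathbf I$ denotes mutual information, and write $\mathbf H$ for entropy.

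The partition generated by $V_{m+1}$ is $T$-invariant. Splitting $X_{m+1}$ into two halves gives
$$\frac{\mathbf H(X_{m+1}\mid V_{m+1})}{n_{m+1}}\le\frac{\mathbf H(X_m\mid V_{m+1})}{n_m}=\frac{\mathbf H(X_m\mid V_m)}{n_m}-\frac{I_m}{n_m}.$$
Hence $\sum_mI_m/2^m<\infty$. Since $|\mathbb P_m|\asymp2^m/m$, we have $I_m/|\mathbb P_m|\to0$ along a subsequence.

For $p\in\mathbb P_m$, set
$$\eta_p=\mathbb E_{j\le2^m}\,(p1_{p\mid\omega+j}-1)\,1_{Q\mid\omega+j}\,\psi(D_pS^jx).$$
This is a function of $(X_m,V_m)$ and $\omega\bmod p$. It is bounded by $3$ and has mean zero in the last variable.

As $U_m$ is independent of $V_m$, the number $I_m$ is the relative entropy of the law of $((X_m,V_m),U_m)$ with respect to the product of its two marginals. Under that product, the $\eta_p$ are independent given $(X_m,V_m)$. The Donsker–Varadhan inequality and Hoeffding's lemma give
$$s\int\sum_{p\in\mathbb P_m}\eta_p\,d\mu\le I_m+\tfrac92s^2|\mathbb P_m|\qquad(s\in\mathbb R).$$
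Optimising in $s$, we get $|\mathbb E_{p\in\mathbb P_m}\int\eta_p\,d\mu|\le(18I_m/|\mathbb P_m|)^{1/2}$.

On the other hand, invariance and covariance give
$$Q\int\eta_p\,d\mu=\int\psi\circ D_p\,d\mu_{pQ}-\int\psi\circ D_p\,d\mu_Q=\int\psi\,d\mu_Q-\int\psi\circ D_p\,d\mu_Q.$$
So $\mathbb E_{p\in\mathbb P_m}\int\psi\circ D_p\,d\mu_Q\to\int\psi\,d\mu_Q$ along the subsequence. By the prime number theorem, these averages have the same limit as the averages over $p\le N$. ∎

## 3. Proof of Theorem 1.1

In this section and the next, $K=\{-1,1\}$. Fix a pattern $\mathbf h$ and put $h=h_\ell$. Write
$$z_k(x)=\prod_jx_{k+h_j},\qquad\Delta(x)=\sum_{j=1}^\ell\prod_{i\ne j}x_{h_i-h_j},\qquad A=\{\Delta\ne0\}.$$
The terms $z_k(x)$ that involve $x_0$ add up to $x_0\Delta(x)$.

Call a cylinder function *outer* if it does not depend on $x_0$. Both $\Delta$ and $1_A$ are outer. For a probability measure $\rho$ on $K^{\mathbb Z}$, define
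$$\theta(\rho)=\int1_A\,\min_{c=\pm1}\rho\big(x_0=c\mid(x_i)_{i\ne0}\big)\,d\rho=\inf_\varphi\rho\big(A\cap\{x_0\ne\varphi\}\big).$$
Here $\varphi$ ranges over outer functions with values $\pm1$. The equality follows by approximating the best measurable predictor of $x_0$ by cylinder functions.

We say that a $T$-invariant measure $\mu$ is *sensitive* for $\mathbf h$ if, for every $\beta>0$, there is $\varepsilon>0$ such that
$$\mu_Q(M_W1_A<\varepsilon)\le\beta\qquad\text{for all }Q\text{ and }W.\tag{3.1}$$
If $\ell$ is odd, then $\Delta$ never vanishes, so every $\mu$ is sensitive.

For a finite set $\mathcal P$ of primes, let
$$\Phi_k(\mathcal P)=\Big\{\prod_{q\in\mathcal P}q^{e_q}: k<e_q\le2k\Big\}.$$
Given a covariant $\mu$, let $\rho_{\mathcal P}$ be any weak limit point, as $k\to\infty$, of the $x$-marginals of $\mathbb E_{Q\in\Phi_k(\mathcal P)}\mu_Q$. By covariance, $\rho_{\mathcal P}$ is invariant under $D_q$ for each $q\in\mathcal P$.

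### 3.1. Lemmas for Theorem 1.1

The first lemma says that, near a highly divisible integer, averaged outer functions do not detect the higher digits of $\omega$.

**Lemma 3.1.** *Let $\mu$ be $T$-invariant, and let $\mathcal P$ be a finite set of primes. Let $Q_0$ have all its prime factors in $\mathcal P$, and let $b$ be an integer not divisible by $Q_0$. Let $J\subset\mathbb Z$ be finite, let $\psi$ be a real outer function, and let $G\colon\mathbb R\to[-1,1]$ be Lipschitz. Put*
$$\Gamma(Q,W)=\int e\Big(\frac{b\omega}{Q_0Q}\Big)\prod_{n\in J}G(M_W\psi)\circ T^{Qn}\,d\mu_Q.$$
*Then $\sup|\Gamma(Q,W)|\to0$ as $k\to\infty$, where the supremum is over $Q\in\Phi_k(\mathcal P)$ and over primorials $W$ divisible by all primes of $\mathcal P$.*

*Proof.* The coordinate $\omega$ is Haar distributed in every ergodic component. By ergodic decomposition and dominated convergence, we may assume that $\mu$ is ergodic.

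Let $f(x,\omega)=x_0$, and expand $\psi=\sum_Ic_I\prod_{i\in I}x_i$, where the finitely many sets $I$ avoid $0$. Let $\varepsilon>0$. With $\mathcal Z$ and $\mathcal Y$ as in Theorem 2.1, put $g=\mathbb E[f\mid\mathcal Z]$ and $\tilde g=\mathbb E[f\mid\mathcal Y]$, so that $\|g-\tilde g\|_1\le\varepsilon$. Then
$$M_W\psi=\sum_Ic_I\,\mathbb E^W_t\prod_{i\in I}T^{it}g.$$
Let $u_W$ be the same expression with $\tilde g$ in place of $g$. It is $\mathcal Y$-measurable.

The integers $t$ coprime to $W$ are equidistributed among the units modulo $Q$. A congruence $it\equiv\omega\pmod Q$ has at most $|i|$ solutions $t$. Therefore
$$\int\mathbb E^W_t\,T^{it}|g-\tilde g|\,d\mu_Q=\int|g-\tilde g|\;\mathbb E^W_t\,Q1_{\omega\equiv it\ (\mathrm{mod}\ Q)}\,d\mu\le|i|\,\varepsilon\prod_{q\in\mathcal P}(1-1/q)^{-1}.$$
It follows that $\|M_W\psi-u_W\|_{L^1(\mu_Q)}=O_{\psi,\mathcal P}(\varepsilon)$, uniformly in $Q$ and $W$. Since $\mu_Q$ is $T^Q$-invariant, replacing $M_W\psi$ by $u_W$ changes $\Gamma(Q,W)$ by $O_{\psi,\mathcal P,J,G}(\varepsilon)$.

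It remains to show that the modified integral vanishes for large $k$. The function $Q1_{Q\mid\omega}\,e(b\omega/(Q_0Q))$ is a sum of characters $e(\xi\omega)$. For each of them, $Q\xi\notin\mathbb Z$ and the denominator of $\xi$ has all its prime factors in $\mathcal P$.

Choose $r$ such that every root of unity that is an eigenvalue of $\mathcal Y$ has order dividing $r$. Once $k$ exceeds all exponents in the factorisation of $r$, none of these $\xi$ lies in $\frac1r\mathbb Z$. Then $\mathbb E[e(\xi\omega)\mid\mathcal Y]=0$, since otherwise it would be an eigenfunction of $\mathcal Y$ with eigenvalue $e(\xi)$. So the modified integral is zero. As $\varepsilon$ was arbitrary, the lemma follows. ∎

**Lemma 3.2.** *Let $\mu$ be covariant and sensitive for $\mathbf h$. Suppose that $x$ and $\omega$ are not independent under $\mu$. Then there is $\theta_0>0$ such that $\theta(\rho_{\mathcal P})\ge\theta_0$ whenever $\mathcal P$ contains a certain fixed finite set of primes.*

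*Proof.* Since $x$ and $\omega$ are not independent, there are a nonempty finite set $J$ and integers $Q_0\nmid b$ such that
$$\delta:=\Big|\int e(b\omega/Q_0)\prod_{n\in J}x_n\,d\mu\Big|>0.$$
By covariance, for every $Q$,
$$\delta=\Big|\int e\Big(\frac{b\omega}{Q_0Q}\Big)\prod_{n\in J}x_{Qn}\,d\mu_Q\Big|.\tag{3.2}$$
Put $\beta=\delta/(4|J|)$, and take $\varepsilon$ from (3.1). Let $\mathcal P$ contain the prime factors of $Q_0$.

Let $\varphi$ be an outer function with values $\pm1$. Set
$$B=A\cap\{x_0\ne\varphi\},\qquad\psi=\varphi1_A,\qquad G(s)=\max(-1,\min(1,s/\varepsilon)).$$
Since $(D_tx)_0=x_0$, we have $|M_W\psi-x_0M_W1_A|\le2M_W1_B$. Wherever $M_W1_A\ge\varepsilon$, we also have $x_0=G(x_0M_W1_A)$. Hence
$$\int|x_0-G(M_W\psi)|\,d\mu_Q\le2\beta+\frac2\varepsilon\int M_W1_B\,d\mu_Q.$$
Substituting this in each factor of (3.2) gives
$$\delta\le|\Gamma(Q,W)|+2|J|\Big(\beta+\frac1\varepsilon\int M_W1_B\,d\mu_Q\Big).$$

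Let $W\to\infty$. By Proposition 2.3, the last integral tends to $\mu_Q(B)$. Now average over $Q\in\Phi_k(\mathcal P)$, and let $k\to\infty$ along the sequence defining $\rho_{\mathcal P}$. Lemma 3.1 yields
$$\delta\le\frac\delta2+\frac{2|J|}\varepsilon\,\rho_{\mathcal P}(B).$$
This holds for every $\varphi$, so we may take $\theta_0=\varepsilon\delta/(4|J|)$. ∎

For a sign sequence $x$ on $\mathbb N$ or $\mathbb Z$, define
$$\operatorname{osc}_{\mathbf h}(x)=\sup_I\Big|\sum_{k\in I}z_k(x)\Big|,$$
where $I$ ranges over finite intervals of the index set. This is an increasing limit of cylinder functions, so it is lower semicontinuous.

Let $\mathbf h^*=\{h-h_j:j\le\ell\}$ be the reflected pattern. For $x\in K^{\mathbb Z}$, put $x^+=(x_n)_{n\ge1}$ and $x^-=(x_{-n})_{n\ge1}$.

**Lemma 3.3.** *If $\operatorname{osc}_{\mathbf h}$ is bounded $\rho$-almost surely, then*
$$\int\operatorname{osc}_{\mathbf h}(x)\,d\rho\ge\frac12\int\big(\operatorname{osc}_{\mathbf h}(x^+)+\operatorname{osc}_{\mathbf h^*}(x^-)\big)\,d\rho+2\theta(\rho).$$

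*Proof.* Fix $(x_i)_{i\ne0}$. Let $x$ and $x'$ be its completions with central sign $1$ and $-1$, respectively. Put $u^+=\operatorname{osc}_{\mathbf h}(x^+)$ and $u^-=\operatorname{osc}_{\mathbf h^*}(x^-)$. Both are finite almost surely.

Define $\Sigma\colon\mathbb Z\to\mathbb Z$ by $\Sigma(-h)=0$ and $\Sigma(n+1)-\Sigma(n)=z_n(x)$. Let $I^+$ and $I^-$ be the smallest intervals containing $\{\Sigma(n):n\ge1\}$ and $\{\Sigma(n):n\le-h\}$. Their lengths are $u^+$ and $u^-$.

Replacing $x$ by $x'$ fixes $I^-$ and translates $I^+$ by $-2\Delta$. If $\Delta\ge0$, then
$$\operatorname{osc}_{\mathbf h}(x)\ge\max I^+-\min I^-,\qquad\operatorname{osc}_{\mathbf h}(x')\ge\max I^--\min I^++2\Delta.$$
If $\Delta<0$, exchange the roles of $x$ and $x'$. In both cases,
$$\operatorname{osc}_{\mathbf h}(x)+\operatorname{osc}_{\mathbf h}(x')\ge u^++u^-+2|\Delta|.$$

Each of the two oscillations is also at least $(u^++u^-)/2$. So their average with weights $s$ and $1-s$ is at least
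$$\tfrac12(u^++u^-)+2|\Delta|\min(s,1-s).$$
Take $s=\rho(x_0=1\mid(x_i)_{i\ne0})$, use $|\Delta|\ge1_A$, and integrate. ∎

### 3.2. Measures of least oscillation

Let $\mathcal C_1$ be the set of dilation invariant probability measures on $K^{\mathbb N}$. Let $\mathcal C_2$ consist of those $\nu\in\mathcal C_1$ with $\int a(n)a(n')\,d\nu(a)=0$ for all $n\ne n'$. Both sets are weakly compact.

**Proposition 3.4.** *Let $\mathcal C$ be $\mathcal C_1$ or $\mathcal C_2$. Suppose that all Furstenberg systems of measures in $\mathcal C$ are sensitive for both $\mathbf h$ and $\mathbf h^*$. Then there are no $\nu\in\mathcal C$ and $C<\infty$ with $\nu(\operatorname{osc}_{\mathbf h}\le C)=1$.*

*Proof.* Suppose otherwise, and fix such a $C$. Call a pair $(\sigma,\nu)$ *admissible* if $\sigma\in\{\mathbf h,\mathbf h^*\}$, $\nu\in\mathcal C$ and $\nu(\operatorname{osc}_\sigma\le C)=1$. By compactness and lower semicontinuity, $\int\operatorname{osc}_\sigma\,d\nu$ attains a minimum $R$ over admissible pairs. Exchanging $\mathbf h$ and $\mathbf h^*$ if necessary, we may assume that it is attained at a pair $(\mathbf h,\nu)$.

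Let $\mu$ be a Furstenberg system of $\nu$. For large $n$, the oscillation of $S^na$ on a fixed window is at most $\operatorname{osc}_{\mathbf h}(a)$. Passing to the limit and then enlarging the window, we get, for every $Q$,
$$\mu_Q(\operatorname{osc}_{\mathbf h}\le C)=1,\qquad\int\operatorname{osc}_{\mathbf h}\,d\mu_Q\le R.\tag{3.3}$$
If $\mathcal C=\mathcal C_2$, then also
$$\int x_ix_j\,d\mu_Q=0\qquad(i\ne j).\tag{3.4}$$
Properties (3.3) and (3.4) pass to averages and to weak limits.

*Case 1: $x$ and $\omega$ are independent.* The law of $x$ is then invariant under $S$ and, by covariance, under every $D_d$. Let $L>C+h$ be an integer. By van der Waerden's theorem, there are $n$ and $d\ge1$ such that $x_n=x_{n+d}=\dots=x_{n+(L-1)d}$ has positive probability. By the two invariances, so does $x_0=x_1=\dots=x_{L-1}$. On this event $\operatorname{osc}_{\mathbf h}(x)\ge L-h>C$, contradicting (3.3).

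*Case 2: $x$ and $\omega$ are not independent.* Lemmas 3.2 and 3.3 give $\theta_0>0$ such that, for all sufficiently large $\mathcal P$,
$$R\ge\frac12\int\big(\operatorname{osc}_{\mathbf h}(x^+)+\operatorname{osc}_{\mathbf h^*}(x^-)\big)\,d\rho_{\mathcal P}+2\theta_0.$$
Let $\rho$ be a weak limit point of $\rho_{\mathcal P}$ as $\mathcal P$ increases to the set of all primes. By lower semicontinuity, the same inequality holds for $\rho$. Moreover, $\rho$ is invariant under every $D_d$.

Let $\nu^\pm$ be the laws of $x^\pm$ under $\rho$. By (3.3), and by (3.4) when $\mathcal C=\mathcal C_2$, the pairs $(\mathbf h,\nu^+)$ and $(\mathbf h^*,\nu^-)$ are admissible. Minimality now gives $R\ge R+2\theta_0$, a contradiction. ∎

### 3.3. Reduction from sequences to measures

Write $\Phi_k=\Phi_k(\{p:p\le k\})$. For each prime $q$ we have $|q\Phi_k\,\triangle\,\Phi_k|=o(|\Phi_k|)$.

**Lemma 3.5.** *If $\operatorname{disc}_{\mathbf h}(a)<\infty$, there is $\nu\in\mathcal C_1$ supported on $\{\operatorname{osc}_{\mathbf h}\le2\operatorname{disc}_{\mathbf h}(a)\}$. If $a$ also satisfies (1.1), one can take $\nu\in\mathcal C_2$.*

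*Proof.* Choose a sequence of values of $N$ along which all the limits
$$\nu_{d,Q}=\lim_N\mathbb E^{\log}_{n\le N}\,\delta_{(a(d(Qn+i)))_{i\ge1}}$$
exist. Each $\nu_{d,Q}$ is supported on the stated closed set. Under (1.1), its distinct coordinates are uncorrelated. Finally, $D_q$ sends $\nu_{d,qQ}$ to $\nu_{dq,Q}$. So any weak limit point of $\mathbb E_{d,Q\in\Phi_k}\nu_{d,Q}$ is dilation invariant and has the required properties. ∎

*Proof of Theorem 1.1.* For odd $\ell$, every $T$-invariant measure is sensitive for $\mathbf h$ and $\mathbf h^*$. Apply Lemma 3.5 and Proposition 3.4 with $\mathcal C=\mathcal C_1$. ∎

## 4. Proof of Theorem 1.3

Furstenberg systems of measures in $\mathcal C_2$ satisfy (3.4). So Theorem 1.3 follows from Lemma 3.5, Proposition 3.4 and the next lemma.

**Lemma 4.1.** *If a $T$-invariant measure $\mu$ satisfies (3.4) for every $Q$, then it is sensitive for every pattern.*

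*Proof.* We may assume that $\ell$ is even. Write $x_n=(-1)^{y_n}$ with $y_n\in\mathbb F_2$. Let $\mathcal D$ be the set of integers occurring an odd number of times among the differences $h_i-h_j$, $i\ne j$. It contains $h$ and $-h$.

If $\Delta(x)=0$, exactly half of the $\ell$ summands of $\Delta(x)$ equal $-1$. Multiplying them gives $\sum_{\delta\in\mathcal D}y_\delta=\ell/2$ in $\mathbb F_2$. Consequently, the function
$$r(n,t)=\frac\ell2+\sum_{\delta\in\mathcal D}y_{n+\delta t}\in\mathbb F_2$$
vanishes unless $D_tS^nx\in A$.

Fix $s\ge1$, and define commuting operators
$$\partial_\delta r(n,t)=r(n-\delta s,t+s)+r(n,t).$$
The operator $\partial_\delta$ annihilates constants and all functions of $n+\delta t$. Hence
$$\prod_{\delta\in\mathcal D\setminus\{h\}}\partial_\delta\,r(n,t)=(\Pi(S^s)y)_{n+ht},\qquad\Pi(X)=\prod_{\delta\in\mathcal D\setminus\{h\}}(1+X^{h-\delta}).$$
Since $\Pi(0)=1$, the polynomial $\Pi$ divides $1+X^{hm}$ in $\mathbb F_2[X]$ for some $m\ge1$. Thus there is $C\in\mathbb N$, depending only on $\mathbf h$, such that
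$$y_{ht}+y_{ht+hms}\ \text{ is a sum of at most $C$ terms }\ r(js,\,t+j's)\ \text{ with }|j|,|j'|\le C.\tag{4.1}$$

Let $0<\beta<1$. By Szemerédi's theorem, there is $L$ such that every subset of $\{1,\dots,L\}$ of density at least $\beta/2$ contains a progression of length $2C+1$. Put
$$c=\frac{\beta}{2L^2},\qquad U=\lceil4/c\rceil,\qquad\varepsilon=\frac1{2UC}.$$
Suppose that, for some $Q$ and $W$, the set $B=\{M_W1_A<\varepsilon\}$ has $\mu_Q(B)>\beta$.

The map $T^{QW}$ preserves $\mu_Q$. With probability at least $\beta/2$, its first $L$ iterates visit $B$ at least $\beta L/2$ times. There are at most $L^2$ progressions of length $2C+1$ in $\{1,\dots,L\}$. By pigeonholing and invariance, there is a positive multiple $s$ of $QW$ such that
$$B'=\bigcap_{|j|\le C}T^{-js}B\qquad\text{satisfies}\qquad\mu_Q(B')\ge c.$$

Since $W\mid s$, almost everywhere on $B'$ we have
$$\mathbb E^W_t\,1_{r(js,\,t+j's)\ne0}\le M_W1_A(S^{js}x)<\varepsilon\qquad(|j|,|j'|\le C).$$
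Use (4.1), and translate $t$ by $ums$. For every $u\ge0$, this gives
$$\mathbb E^W_t\,1\big[x_{ht+uhms}\ne x_{ht+(u+1)hms}\big]\le C\varepsilon\qquad\text{on }B'.$$
By the union bound,
$$\mathbb E^W_t\,\big|\mathbb E_{0\le u<U}\,x_{ht+uhms}\big|^2\ge1-UC\varepsilon=\tfrac12\qquad\text{on }B'.$$
By (3.4), the left-hand side has $\mu_Q$-integral exactly $1/U$. Hence $c/2\le1/U\le c/4$, a contradiction. This proves (3.1). ∎

## 5. Optimality of the results

### 5.1. Proof of Proposition 1.2

Let $\ell=2r$. Choose a set $E$ of $r$ non-negative integers containing $0$, and take $\mathbf h=2E\cup(2E+1)$. Let $f$ be completely multiplicative, with $f(2)=\pm1$, and equal to $\chi\in\{\chi_{-4},\chi_{-8}\}$ on odd integers. Then
$$z_{2m-1}(f)+z_{2m}(f)=\prod_{j\in E}f(2m+2j)\cdot\Big(\prod_{j\in E}\chi(2m+2j-1)+\prod_{j\in E}\chi(2m+2j+1)\Big).\tag{5.1}$$
The bracket vanishes exactly when $\prod_{j\in E}\chi(4(m+j)^2-1)=-1$.

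If $r$ is odd, take $\chi=\chi_{-4}$. Every factor in this product is then $-1$.

If $r$ is even, take $\chi=\chi_{-8}$, and let $E$ have an odd number of elements of each parity. A factor is $-1$ exactly when $m+j$ is even, so the product is again $-1$.

In both cases (5.1) vanishes for all $m$, and all partial sums lie in $\{0,\pm1\}$. Dilating $f$ does not change them. For $\ell=2$ we have $E=\{0\}$ and $\mathbf h=\{0,1\}$. ∎

### 5.2. Proof of Theorem 1.5

For $\chi_{-4}$, boundedness was just shown. For $\chi_{-8}$, expression (5.1) with $E=\{0\}$ equals $2f(2)\chi_{-4}(m)\chi_{-8}(m)$. This has bounded partial sums, because $\chi_{-4}\chi_{-8}$ is a non-principal character.

Conversely, suppose that $\Sigma(n)=\sum_{k<n}f(k)f(k+1)$ is bounded. By Corollary 1.4, there is a real primitive character $\chi$, possibly trivial, such that
$$\mathcal E=\{p:f(p)\ne\chi(p)\}\qquad\text{satisfies}\qquad\sum_{p\in\mathcal E}1/p<\infty.$$
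The set $\mathcal E$ contains the primes dividing the conductor. It is nonempty, since $f\not\equiv1$.

Factor $\chi=\prod_q\chi_q$ into characters of prime power conductor. Define $f_q$ on $\mathbb Z_q\setminus\{0\}$ by
$$f_q(q^vu)=c_q^v\chi_q(u)\quad(u\in\mathbb Z_q^\times),\qquad c_q=f(q)\prod_{q'\ne q}\chi_{q'}(q).$$
Checking on primes shows that $f=\prod_qf_q$ on $\mathbb N$. If $q\notin\mathcal E$, then $f_q\equiv1$. If $q\in\mathcal E$, then $f_q$ takes both signs, on sets of positive measure, in every neighbourhood of $0$.

Put $Z_q(\omega)=f_q(\omega)f_q(\omega+1)$, and let $Z=\prod_{q\in\mathcal E}Z_q$ on $\widehat{\mathbb Z}$. If $q$ does not divide the conductor, then $Z_q(\omega)=1$ unless $q\mid\omega(\omega+1)$. So the product converges almost everywhere. Truncating it, and using $\sum_{q\in\mathcal E}1/q<\infty$, we obtain for every $\xi\in\mathbb Q/\mathbb Z$
$$\lim_{N\to\infty}\mathbb E_{n\le N}f(n)f(n+1)e(-\xi n)=\int Z(\omega)e(-\xi\omega)\,d\omega=:\widehat Z(\xi).$$
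Summation by parts and Bessel's inequality for the bounded sequence $\Sigma$ give
$$\widehat Z(0)=0,\qquad\sum_{\xi\ne0}\frac{|\widehat Z(\xi)|^2}{|e(\xi)-1|^2}<\infty.\tag{5.2}$$

Fix $q\in\mathcal E$ and put $\sigma=\chi_q(-1)$. The function $Z_q(\omega)-f_q(\omega)-\sigma f_q(\omega+1)$ equals $-\sigma$ near $0$ and near $-1$, so it extends to a locally constant function on $\mathbb Z_q$. Hence, for large $k$ and $q\nmid b$,
$$\widehat Z_q(b/q^k)=\widehat f_q(b/q^k)\,\big(1+\sigma e(b/q^k)\big).$$

The modulus of $\widehat f_q(b/q^k)$ does not depend on $b$, because $f_q(u\omega)=\chi_q(u)f_q(\omega)$ for units $u$. The relation $f_q(q\omega)=c_qf_q(\omega)$ gives $\widehat f_q(b/q^k)=c_qq^{-1}\widehat f_q(b/q^{k-1})$ for large $k$. So $|\widehat f_q(b/q^k)|=\gamma q^{-k}$ for large $k$. Here $\gamma>0$, since $f_q$ is not almost everywhere equal to a locally constant function.

Let $Z'=\prod_{q'\ne q}Z_{q'}$, and suppose that $\widehat{Z'}(\xi')\ne0$. Write $\xi'=b'/r$ with $q\nmid r$. Choose $1\le j_k\le rq$ with $j_k\equiv b'q^k\pmod r$ and $j_k\equiv1\pmod q$, and put $\xi_k=j_k/(rq^k)$. Then $0<\xi_k\le q^{1-k}$, and $\xi_k-\xi'$ has denominator exactly $q^k$. Thus, for large $k$,
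$$\frac{|\widehat Z(\xi_k)|}{|e(\xi_k)-1|}\ge\frac{\gamma}{2\pi q}\,|\widehat{Z'}(\xi')|\,\big|1+\sigma e(\xi_k-\xi')\big|.$$
By (5.2), the left-hand side tends to zero. Therefore $e(\xi')=-\sigma$.

So $Z'$ has a single nonzero Fourier coefficient, and it agrees almost everywhere with a locally constant function. If $\mathcal E$ contained another prime $q'$, Fubini's theorem would give the same property for $Z_{q'}$. This is impossible, because $Z_{q'}=f_{q'}$ near $0$.

Hence $\mathcal E=\{q\}$ and $Z'=1$, which forces $\sigma=-1$. If $q$ is odd, then $\chi$ is the Legendre symbol, and
$$\widehat Z(0)=\frac1q\sum_{n\bmod q}\chi(n(n+1))+(1+\sigma)\int_{q\mathbb Z_q}f_q=-\frac1q,$$
contrary to (5.2). Thus $q=2$, and $\chi$ is $\chi_{-4}$ or $\chi_{-8}$. ∎

## 6. Proof of Theorem 1.6

We use the following result of Frantzikinakis and Host.

**Theorem 6.1** ([FH, Section 3]). *Let $(Y,m,T)$ be any invertible probability preserving system on a Lebesgue space. Define a shift-invariant measure $\widetilde m$ on $Y^{\mathbb Z}$ by*
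$$\int\prod_{|j|\le L}F_j(y_j)\,d\widetilde m=\lim_{N\to\infty}\mathbb E_{p\le N}\int\prod_{|j|\le L}T^{pj}F_j\,dm.$$
*Then the shift on $(Y^{\mathbb Z},\widetilde m)$ has no eigenvalue $e(\beta)$ with $\beta$ irrational.*

**Lemma 6.2.** *Let $\nu$ be a dilation invariant probability measure on $K^{\mathbb N}$, where $K$ is a compact metric space. Let $\varphi$ be a cylinder function, and let $P_1$ be a non-constant real polynomial with irrational leading coefficient. Then*
$$\lim_{N\to\infty}\mathbb E^{\log}_{n\le N}\,e(P_1(n))\int\varphi(S^nb)\,d\nu(b)=0.$$

*Proof.* First let $P_1(n)=\beta n$. Along any subsequence, pass to a weak limit $\kappa$ of
$$\mathbb E^{\log}_{n\le N}\int\delta_{(S^nb,\,n,\,n\beta)}\,d\nu(b)$$
on $K^{\mathbb Z}\times\widehat{\mathbb Z}\times\mathbb T$. Denote the coordinates by $(x,\omega,\tau)$. The $(x,\omega)$-marginal is covariant. Let $m$ be the $x$-marginal.

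By Proposition 2.3 with $Q=1$, the map $(x^{(j)})_{j\in\mathbb Z}\mapsto(x^{(j)}_0)_{j\in\mathbb Z}$ sends $\widetilde m$ to $m$. So $(K^{\mathbb Z},m,S)$ is a factor of the system in Theorem 6.1, and $e(\beta)$ is not one of its eigenvalues.

The function $\mathbb E_\kappa[e(\tau)\mid x]$ is multiplied by $e(\beta)$ under $S$, so it vanishes. The limit in question is therefore $\int\varphi(x)e(\tau)\,d\kappa=0$.

For higher degree, we use induction. Consider the vectors $v_n=e(P_1(n))\,\varphi\circ S^n\in L^2(\nu)$. For $u\ge1$, the induction hypothesis applies to the cylinder function $(\varphi\circ S^u)\overline\varphi$ and the polynomial $P_1(n+u)-P_1(n)$. It gives $\mathbb E^{\log}_{n\le N}\langle v_{n+u},v_n\rangle\to0$. Van der Corput's lemma completes the induction. ∎

*Proof of Theorem 1.6.* Suppose that the supremum is $C<\infty$. Take $K=\mathbb S^\ell$ and $a=(a_1,\dots,a_\ell)$. Let $\psi(x)$ be the product, over $j\le\ell$, of the $j$-th coordinates of $x_{h_j}$.

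Let $\nu$ be a weak limit point of $\mathbb E_{d\in\Phi_k}\delta_{D_da}$. It is dilation invariant, and every $b$ in its support satisfies
$$\Big|\sum_{u\le H}e(P(n+u))\,\psi(S^{n+u}b)\Big|\le2C\qquad(n,H\ge1).$$
Square this inequality, integrate with respect to $\nu$, and average logarithmically in $n$. The diagonal terms contribute $H$. For $u\ne u'$, the polynomial $P(n+u)-P(n+u')$ is non-constant and has irrational leading coefficient, so the other terms tend to zero by Lemma 6.2. Hence $H\le4C^2$ for every $H$, a contradiction. ∎
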